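\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\nb}{\overline n}

\title[Large fluctuations in random complex zeroes]
{Large fluctuations in random complex zeroes:\\ Systems of equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
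We prove a Bernstein-type inequality for smooth linear statistics of the common zeroes of $k$ independent Gaussian entire functions in $\C^m$, for every $k\le m$. It shows that a ball of radius $R$ contains no common zeroes with probability $\exp(-\Theta(R^{2m+2}))$.

The same inequality holds for Gaussian sections of the $N$-th power of a positive line bundle, in particular for Kostlan systems of polynomials of degree $N$. There, a fixed deviation from equidistribution has probability at most $e^{-cN^{m+1}}$, and this speed is optimal. To our knowledge, it had been established only for a single equation, the best bound for systems being $e^{-cN}$. We also prove the Jancovici--Lebowitz--Manificat law for the number of solutions of $m$ equations in a ball of $\C^m$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{} Fix $1\le k\le m$. Let $F=(F_1,\dots,F_k)$ consist of independent copies of the Gaussian entire function (G.E.F.)
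\[
\sum_{\nu\in\mathbb Z_+^m}\zeta_\nu\frac{z^\nu}{\sqrt{\nu!}}\,,\qquad z\in\C^m,
\]
whose coefficients $\zeta_\nu$ are independent standard complex Gaussians. Almost surely, $\cZ=F^{-1}\{0\}$ is a complex submanifold of codimension $k$. Its law is invariant under translations and unitary maps. When $k=m$, it is a point process, which Bleher, Shiffman and Zelditch \cite{BSZ} identified as the universal local limit for the solutions of Gaussian systems of equations on projective manifolds.

\subsection{Linear statistics of zeroes}
Put $dd^c=\frac{\rm i}{2\pi}\partial\bar\partial$ and $\omega=dd^c|z|^2$. Volumes are taken with respect to the measure $\mu=\omega^m$, so the ball $B_R=\{|z|<R\}$ has volume $R^{2m}$. A \emph{test form} is a real compactly supported $C^2$-form $\phi$ of bidegree $(m-k,m-k)$. It defines the linear statistic
\[
n(\phi)=\int_{\cZ}\phi,\qquad \nb(\phi)=n(\phi)-\Ex n(\phi).
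\]
For $k=m$, this is the sum of the values of the function $\phi$ over the zeroes. The mean is given by the formula \cite{EK,SZ1}
\begin{equation}\label{eq:mean}
\Ex n(\phi)=\int\phi\wedge\omega^k .
\end{equation}

Nazarov and Sodin \cite{NS2} single out three basic problems about linear statistics: the variance, asymptotic normality, and large fluctuations. For $m=1$ they treated the first two in \cite{NS}, following Sodin and Tsirelson \cite{ST}. In arbitrary codimension, on compact manifolds, the variance was found by Shiffman and Zelditch \cite{SZ1,SZ2}, and asymptotic normality was recently proved by Guo \cite{Guo}. This paper deals with the third problem.

Below, $c$ and $C$ are positive constants that may change from line to line. Unless stated otherwise, they depend only on $m$. We write $a\lesssim b$ for $a\le Cb$, and $a\simeq b$ for $a\lesssim b\lesssim a$.

\subsection{Large fluctuations}

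\begin{theorem}\label{thm:main}
Let $\phi$ be a test form with $\|dd^c\phi\|_\infty\le1$, and let $V$ be the volume of the unit neighbourhood of the support of $dd^c\phi$. Then, for every $t>0$,
\begin{equation}\label{eq:main}
\Pb\{|\nb(\phi)|\ge t\}\le C\exp\bigl[-c\min(t^2/V,\,t)\bigr].
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:hole}
For every $1\le k\le m$ and all large $R$,
\[
e^{-CR^{2m+2}}\le\Pb\{\cZ\cap B_R=\varnothing\}\le e^{-cR^{2m+2}}.
\]
\end{corollary}

For the upper bound, take $\phi=cR^2h(z/R)\,\omega^{m-k}$ with a smooth bump $h\ge0$ supported in $B_1$. Then $V\simeq R^{2m}$ and $\Ex n(\phi)\simeq R^{2m+2}$, while $n(\phi)=0$ on the event in question. The lower bound already holds for the smaller event that $F_1$ has no zeroes in $B_R$, by a theorem of Zrebiec \cite{Zr}. So, up to a constant in the exponent, it is as hard for a system to have no solution in a ball as it is for one of its equations.

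\subsection{Polynomial systems and positive line bundles}
Let $X$ be a compact connected complex manifold of dimension $m$, and let $L$ be a Hermitian holomorphic line bundle on $X$ with positive Chern form $\gamma$. Give $H^0(X,L^N)$ the scalar product of $L^2(\gamma^m)$. Let $F_1,\dots,F_k$ be independent standard Gaussian vectors in this space, and define $\cZ$ and $n(\phi)$ as before. The bundle $\mathcal O(1)$ on $\C\mathbb P^m$ gives the Kostlan, or Shub--Smale, polynomial systems of degree $N$. In the next theorem, forms are measured in the metric $\gamma$, and the constants depend on $X$ and $L$.

\begin{theorem}\label{thm:bundle}
For all large $N$, every test form with $\|dd^c\phi\|_\infty\le1$, and every $\delta>0$,
\[
\Pb\{N^{-k}|\nb(\phi)|\ge\delta\}\le C\exp\bigl[-c\min(\delta^2N^{m+2},\,\delta N^{m+1})\bigr].
\]
Moreover, for $\delta\ge C/N$,
\[
\Pb\Bigl\{\,\sup_{\|dd^c\phi\|_\infty\le1}\Bigl|N^{-k}n(\phi)-\int_X\phi\wedge\gamma^k\Bigr|\ge\delta\Bigr\}\le Ce^{-c\delta N^{m+1}}.
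\]
\end{theorem}

Neither power of $N$ can be increased. The first corresponds to the order $N^{2k-m-2}$ of the variance \cite{SZ2}. As for the second, the theorem shows that $\cZ$ misses a given non-empty open set $U$ with probability at most $Ce^{-c(U)N^{m+1}}$. If some section of $L$ has no zeroes on $\overline U$, then already $F_1$ has no zeroes in $U$ with probability at least $e^{-C(U)N^{m+1}}$ \cite{SZZ}.

\subsection{The number of solutions in a ball}
We return to $\C^m$ and take $k=m$. Let $n(R)$ be the number of points of $\cZ$ in $B_R$, so that $\Ex n(R)=R^{2m}$. Put
\[
\Phi(\alpha)=
\begin{cases}
2\alpha-(2m-1), & m-\frac12<\alpha\le 2m-1,\\
3\alpha-2(2m-1), & 2m-1\le\alpha\le 2m,\\
(1+\frac1m)\,\alpha, & \alpha\ge 2m.
\end{cases}
\]

\begin{theorem}\label{thm:JLM}
Let $m-\frac12<\alpha\le2m$. Then, for all large $R$,
\[
-\log\Pb\bigl\{|n(R)-R^{2m}|\ge R^\alpha\bigr\}\simeq R^{\Phi(\alpha)}.
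\]
For $\alpha>2m$, the left-hand side lies between $cR^{\Phi(\alpha)}$ and $CR^{\Phi(\alpha)}\log R$. The constants may depend on $m$ and $\alpha$.
\end{theorem}

\subsection{Comparing with earlier results}
For $m=1$, the hole probability was estimated by Sodin and Tsirelson \cite{ST}, and Tsirelson \cite{Ts} found precise moderate deviations for smooth statistics. The exponents $\Phi(\alpha)$ are then those predicted by Jancovici, Lebowitz and Manificat \cite{JLM} for the planar Coulomb gas. For zeroes they were established by Krishnapur \cite{Kr} and by Nazarov, Sodin and Volberg \cite{NSV}. For one equation in several variables and a fixed relative deviation, the speeds $R^{2m+2}$ and $N^{m+1}$ are due to Zrebiec \cite{Zr} and to Shiffman, Zelditch and Zrebiec \cite{SZZ}.

The point of this paper is the case $k\ge2$. The best earlier estimate we know of there is the bound $N^Ce^{-c\delta N}$ of Dinh and Sibony \cite{DS}. The proofs for $k=1$ rely on the fact that the current of integration over $\cZ$ depends linearly on $\log|F|$, so that an $L^1$-estimate of this function suffices. For $k\ge2$, this current is the Monge--Amp\`ere product $(dd^c\log|F|^2)^k$, and such products are not continuous in the $L^1$-topology.

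\subsection{Some questions}
We do not identify the constants in the exponents. In particular, we do not know whether $R^{-2m-2}\log\Pb\{\cZ\cap B_R=\varnothing\}$ converges when $k\ge2$, nor how the limit would depend on $k$. For $\alpha>2m$, Theorem~\ref{thm:JLM} leaves a logarithmic gap. When $m=1$ the logarithm is known to be present \cite{Kr}.

\subsection{Idea of the proof of Theorem~\ref{thm:main}}
Put $|F|_*=|F|e^{-|z|^2/2}$, and cut off the potential $\log|F|_*^2$ at depth $s$. The resulting error in $n(\phi)$ is controlled by a Monge--Amp\`ere mass of the wells in which $|F|_*^2$ is smaller than about $e^{-s}$. Each \emph{independent} value of $F$ that is so small costs a factor $e^{-cs}$ in probability. The danger is that a large mass might be produced by few independent values, for instance when many sheets of $\{F_1=0\}$ run close together.

We exclude this by using that the logarithm of the conditional variance of $F$, given its values at $r$ points, is plurisubharmonic. The comparison principle of Bedford and Taylor \cite{BT}, applied in the manner of Ko{\l}odziej \cite{Ko}, shows that the set where $F$ is almost determined by these values carries mass $O(r)$. Hence, a large mass always contains proportionally many nearly independent small values. We count them by integrating against a power of the Gram determinant. Such integrals were related to the Monge--Amp\`ere energy by Berman \cite{Be}.

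The truncated potential is treated by almost independence of distant regions, an idea central to \cite{NSV,NS,Ts}. We implement it with the Brascamp--Lieb inequality. For Theorem~\ref{thm:JLM}, we also borrow from \cite{NS} the splitting of a test function into low and high frequency parts.

\section{The random potential}

\subsection{Regular ensembles}
The following setting covers both models. Let $X$ be a connected complex manifold of dimension $m$, and let $\cH$ be a Hilbert space of holomorphic sections of a line bundle on $X$, with an orthonormal basis $(g_j)$. Assume that, in local frames, $K=\sum_j|g_j|^2$ converges locally uniformly and is positive, and that $\omega=dd^c\log K$ is a K\"ahler form. Let $d$ be its distance, and $\mu=\omega^m$.

For a section $g$, or a tuple of sections, put $|g|_*=|g|/\sqrt K$. There are unit vectors $e_x\in\cH$ such that $|g|_*(x)=|\langle g,e_x\rangle|$ for all $g\in\cH$. We call $\cH$ \emph{regular} with constant $C_0$ if the following conditions hold.
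\begin{enumerate}
\item[(R1)] Every point is the centre of a holomorphic chart onto the unit ball of $\C^m$ in which $C_0^{-1}dd^c|z|^2\le\omega\le C_0\,dd^c|z|^2$ and, in a suitable frame, $C_0^{-1}\le K\le C_0$.
\item[(R2)] Balls of radius $\rho\ge1$ have volume at most $C_0\rho^{2m}$.
\item[(R3)] $|\langle e_x,e_y\rangle|\le C_0e^{-d(x,y)/C_0}$ for all $x,y\in X$.
\end{enumerate}
The components of $F$ are now independent copies of $\sum_j\zeta_jg_j$. Formula \eqref{eq:mean} remains true; it does not use (R1)--(R3). From now on, constants may depend on $C_0$.

\begin{theorem}\label{thm:general}
Let $\cH$ be regular, let $E\subset X$ be compact, and let $V$ be the volume of the unit neighbourhood of $E$. Consider the test forms $\phi$ such that $dd^c\phi$ is supported by $E$ and $\|dd^c\phi\|_\infty\le1$. Each of them satisfies \eqref{eq:main}. Moreover,
\begin{equation}\label{eq:uniform}
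\Pb\Bigl\{\sup_\phi|\nb(\phi)|\ge t\Bigr\}\le Ce^{-ct},\qquad t\ge CV .
\end{equation}
\end{theorem}

For the G.E.F., $K=e^{|z-x|^2}$ in the frame $e^{\langle z,x\rangle-|x|^2/2}$, and $|\langle e_x,e_y\rangle|=e^{-|x-y|^2/2}$. Thus Theorem~\ref{thm:main} is a special case.

\subsection{Cells}
Take a maximal $c$-separated subset of $X$, with $c$ so small that the chart balls of radius $\frac1{10}$ around its points cover $X$. A \emph{cell} $Q$ is the chart ball of radius $\frac15$ around one of these points $x_Q$. The concentric balls of radii $\frac25$ and $\frac35$ are denoted by $Q'$ and $Q''$. By (R1) and (R2), they have bounded overlap. Fix a smooth partition of unity $(\chi_Q)$ subordinate to the cells, with $|d\chi_Q|+|dd^c\chi_Q|\lesssim1$.

The mean value inequality gives the first of the estimates
\begin{equation}\label{eq:submean}
\sup_{Q'}|g|_*^2\lesssim\int_{Q''}|g|_*^2\dd\mu,\qquad\quad
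\int_X|g|_*^2\dd\mu\lesssim\|g\|_{\cH}^2 .
\end{equation}
The second follows from (R2), (R3) and Schur's test for the kernel $\langle e_y,e_x\rangle$.

For a smooth real function $w$, put $\omega[w]=\omega+dd^cw$. We call $w$ \emph{$\omega$-psh} if $\omega[w]\ge0$. The Chern--Levine--Nirenberg inequality \cite[Ch.~III, \S3]{De}, applied to $w+\log K$ and $\log K$, says that such functions satisfy
\begin{equation}\label{eq:CLN}
\int_Q\omega[w]^j\wedge\omega^{m-j}\lesssim\Bigl(1+\sup_{Q'}|w|\Bigr)^j,\qquad 0\le j\le m.
\end{equation}

We measure the size of $F$ near $Q$ by
\[
M_Q=1+\sup_{y\in X}|F|_*(y)\,e^{-d(y,x_Q)} .
\]
Note that $\log M_Q$ is a $1$-Lipschitz function of $x_Q$.

\begin{lemma}\label{lem:M}
If $\Lambda$ is a family of $V$ cells, then
\[
\Pb\Bigl\{\sum_{Q\in\Lambda}M_Q^2\ge t\Bigr\}\le e^{-ct},\qquad t\ge CV.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:M}]
Put $\psi(y)=\sum_{Q\in\Lambda}e^{-2d(y,x_Q)}$. Then $\psi\lesssim1$ and $\int\psi\dd\mu\lesssim V$. By \eqref{eq:submean}, $\sum M_Q^2\lesssim V+\int\psi|F|_*^2\dd\mu$. The last integral is a non-negative quadratic form in standard Gaussians. Its trace is $k\int\psi\dd\mu\lesssim V$, and its norm is $\lesssim1$ by \eqref{eq:submean}. Diagonalizing it, we get $\Ex\exp(c\sum M_Q^2)\le e^{CV}$.
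\end{proof}

\subsection{Truncating the potential}
For $s\ge0$, put
\[
u_s=\log\bigl(|F|_*^2+e^{-s}\bigr),\qquad \omega_s=\omega[u_s],\qquad
\theta_s=-\frac{\partial u_s}{\partial s}=\frac{e^{-s}}{|F|_*^2+e^{-s}}\le1 .
\]
Locally, $\omega_s=dd^c\log(|F|^2+e^{-s}K)$, so $u_s$ is smooth and $\omega$-psh. By Sard's theorem, $0$ is almost surely a regular value of $F$. In that case, $(dd^c\log|F|^2)^k$ is the current of integration over $\cZ$ (King's formula). This product is continuous under decreasing plurisubharmonic approximation of $\log|F|^2$, since $\cZ$ has codimension $k$; see \cite[Ch.~III, \S\S4, 8]{De} for both facts. Hence $\int\phi\wedge\omega_s^k\to n(\phi)$ as $s\to\infty$. Since $\partial_s\omega_s^k=-k\,dd^c\theta_s\wedge\omega_s^{k-1}$, integration by parts gives
\begin{align}
\int\phi\wedge(\omega_s^k-\omega^k)&=\sum_{j=0}^{k-1}\int u_s\,\omega_s^j\wedge\omega^{k-1-j}\wedge dd^c\phi,\label{eq:shallow}\\
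n(\phi)-\int\phi\wedge\omega_s^k&=-k\int_s^\infty\Bigl(\int\theta_\sigma\,\omega_\sigma^{k-1}\wedge dd^c\phi\Bigr)\dd\sigma.\label{eq:deep}
\end{align}
We introduce the positive measures $\nu_\sigma$ and the local energies $\cE_Q(s)$:
\[
\nu_\sigma=\theta_\sigma\,\omega_\sigma^{k-1}\wedge\omega^{m-k+1},\qquad
\cE_Q(s)=\int_s^\infty\nu_\sigma(Q)\dd\sigma .
\]
The coefficients of a positive form are dominated by its trace. Therefore, if the cells of a family $\Lambda$ cover the support of $dd^c\phi$, then \eqref{eq:deep} yields
\begin{equation}\label{eq:error}
\Bigl|n(\phi)-\int\phi\wedge\omega_s^k\Bigr|\lesssim\|dd^c\phi\|_\infty\sum_{Q\in\Lambda}\cE_Q(s).
\end{equation}

In the chart of a cell $Q$, we have $\omega_\sigma=dd^c\log|G|^2$, where $G=(F,(e^{-\sigma/2}g_j)_j)$ is a holomorphic map to a Hilbert space. By Cauchy's estimates, $|G'|\lesssim M_Q$ on $Q$. Hence $\omega_\sigma\lesssim M_Q^2(|F|_*^2+e^{-\sigma})^{-1}\omega$ there. Put $p=k-\frac12$. Since $(a+b)^k\ge a^pb^{1/2}$ for $a,b\ge 0$, we obtain
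\begin{equation}\label{eq:density}
\nu_\sigma\lesssim e^{-\sigma/2}M_Q^{2k-2}\,|F|_*^{-2p}\,\mu\qquad\text{on }Q.
\end{equation}
At each point, $|F|_*$ is distributed as the length of a standard Gaussian vector in $\C^k$, which has negative moments of all orders below $2k$. By Lemma~\ref{lem:M}, all moments of $M_Q$ are bounded. So H\"older's inequality gives
\begin{equation}\label{eq:Emean}
\Ex\,\cE_Q(s)\lesssim e^{-s/2}.
\end{equation}

\section{Deep wells}\label{sec:wells}

In this section, $\Lambda$ is a family of $V$ cells, $\Omega$ is their union, and $\eps=\frac1{12k}$. The next estimate is the main step of the paper.

\begin{theorem}\label{thm:wells}
For $s\ge2/\eps$ and $t\ge CVe^{-\eps s}$,
\[
\Pb\Bigl\{\sum_{Q\in\Lambda}\cE_Q(s)\ge t\Bigr\}\le Ce^{-ct}.
\]
\end{theorem}

\subsection{What is determined by $r$ linear conditions}
For a closed subspace $W\subset\cH$ with orthogonal projection $P_W$, put
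\[
\beta_W(x)=\|P_We_x\|^2=K_W(x)/K(x)\in[0,1].
\]
Here $K_W$ is built from an orthonormal basis of $W$ in the same way as $K$.

\begin{lemma}\label{lem:key}
Let $W$ have codimension at most $r$. Then

{\rm(i)} for all but at most $Cr$ cells $Q$, we have $\beta_W\ge\frac12$ on $Q'$;

{\rm(ii)} for every smooth $\omega$-psh function $w\le0$ on $X$ and every $0\le j\le m$,
\[
\int_{\{\log\beta_W<w-1\}}\omega[w]^j\wedge\omega^{m-j}\le Cr .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
The function $1-\beta_W$ is the sum of $|g|_*^2$ over an orthonormal basis of $W^\perp$. By \eqref{eq:submean}, $\sum_Q\sup_{Q'}(1-\beta_W)\lesssim r$. This proves (i).

Call the exceptional cells in (i) bad and the others good. Put $\chi=\sum_{Q\text{ bad}}\chi_Q$. This function has compact support and equals $1$ on $\{\beta_W<\frac12\}$. The form $dd^c\chi$ is bounded, and it vanishes outside the good cells that meet a bad one. There are $\lesssim r$ such cells.

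Fix $0<\tau<1$ and let $v=\log(\beta_W+\tau)$. This function is smooth, and $\omega[v]=dd^c\log(K_W+\tau K)\ge0$. If $Q$ is good, then $|v|\le1$ on $Q'$. Integration by parts and \eqref{eq:CLN} give
\begin{equation}\label{eq:massv}
\int\chi\,\omega[v]^j\wedge\omega^{m-j}
=\int\chi\dd\mu+\sum_{i=0}^{j-1}\int v\,dd^c\chi\wedge\omega[v]^i\wedge\omega^{m-1-i}\lesssim r .
\end{equation}

Now we compare $w$ with $v$. Put $y=w-1-v$. On $\{y>0\}$ we have $\beta_W<e^{-1}$, and hence $\chi=1$. Next,
\[
(\omega[v]^j-\omega[w]^j)\wedge\omega^{m-j}=-dd^cy\wedge S,\qquad
S=\sum_{i=0}^{j-1}\omega[v]^i\wedge\omega[w]^{j-1-i}\wedge\omega^{m-j},
\]
and the form $S$ is closed and positive. Let $\rho\colon\mathbb R\to[0,1]$ be smooth, non-decreasing, and zero on $(-\infty,0]$. Then $\rho(y)\le\chi$, so $\rho(y)$ has compact support, and
\[
-\int\rho(y)\,dd^cy\wedge S=\int\rho'(y)\,\frac{\rm i}{2\pi}\,\partial y\wedge\bar\partial y\wedge S\ge0 .
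\]
Together with \eqref{eq:massv}, this gives $\int\rho(y)\,\omega[w]^j\wedge\omega^{m-j}\lesssim r$. To get (ii), let $\rho$ increase to the indicator of $(0,\infty)$, and then let $\tau\downarrow0$.
\end{proof}

\subsection{Counting independent small values}
For $r\ge0$, define
\[
I_r=\inf_{\operatorname{codim}W\le r}\ \int_\Omega\beta_W^{\,p}\,|F|_*^{-2p}\dd\mu .
\]
The sequence $I_r$ is non-increasing, and $I_0<\infty$ almost surely. The integral depends continuously on $P_W$, so the infimum can be taken over a fixed countable set and is measurable.

\begin{lemma}\label{lem:moment}
For every $l\ge1$, we have $\Ex\{I_0I_1\cdots I_{l-1}\}\le(CV)^l$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
Given $x_1,\dots,x_l\in\Omega$, let $W_i$ consist of the sections in $\cH$ that vanish at $x_1,\dots,x_{i-1}$. Its codimension is at most $i-1$. Put $b_i=\beta_{W_i}(x_i)$. Integrating first in $x_l$, then in $x_{l-1}$, and so on, we see that
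\[
I_0\cdots I_{l-1}\le\int_{\Omega^l}\ \prod_{i=1}^l b_i^{\,p}\,|F|_*(x_i)^{-2p}\dd\mu(x_1)\cdots\dd\mu(x_l).
\]
Fix the points, and assume that all $b_i>0$; otherwise the integrand vanishes almost surely. Given $F(x_1),\dots,F(x_{i-1})$, the vector $F(x_i)/\sqrt{b_iK(x_i)}$ is a translate of a standard Gaussian vector in $\C^k$. Since $2p<2k$, the conditional expectation of the $i$-th factor is at most $C$. Thus the integrand has expectation at most $C^l$, while $\mu(\Omega)\lesssim V$.
\end{proof}

Let $\Omega_\sigma$ be the union of the cells $Q\in\Lambda$ with $M_Q\le e^{\eps\sigma}$.

\begin{lemma}\label{lem:mass}
For all $\sigma\ge2/\eps$ and $r\ge0$, we have $\nu_\sigma(\Omega_\sigma)\lesssim r+e^{-\sigma/4}I_r$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mass}]
First we modify $u_\sigma$ to make it negative. Put $\eta=\sum_Q\chi_Q\log M_Q^2$, the sum being taken over all cells. By the Lipschitz property of $\log M_Q$, we have $|dd^c\eta|\lesssim1$, and $|\eta-\log M_Q^2|\lesssim1$ on each cell $Q$. In particular, $u_\sigma\le\eta+C_1$ on $X$ for a constant $C_1$. Put
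\[
w=A^{-1}(u_\sigma-\eta-C_1)\le0 .
\]
If the constant $A$ is large enough, then
\[
\omega[w]=A^{-1}\bigl(\omega_\sigma+(A-1)\omega-dd^c\eta\bigr)\ge A^{-1}\omega_\sigma\ge0,
\]
and on $\Omega_\sigma$ we have
\[
w-1\ge-A^{-1}(\sigma+2\eps\sigma+C)-1\ge-\tfrac12\eps\sigma-1\ge-\eps\sigma .
\]

Let $W$ have codimension at most $r$. Lemma~\ref{lem:key}(ii) with $j=k-1$ gives
\[
\nu_\sigma\bigl(\Omega_\sigma\cap\{\beta_W<e^{-\eps\sigma}\}\bigr)\le A^{k-1}Cr .
\]
On the rest of $\Omega_\sigma$ we use \eqref{eq:density}. Since $(2k-2+p)\eps\le\frac14$, it gives
\[
\nu_\sigma\lesssim e^{-\sigma/2}e^{(2k-2+p)\eps\sigma}\beta_W^{\,p}|F|_*^{-2p}\mu\le e^{-\sigma/4}\beta_W^{\,p}|F|_*^{-2p}\mu .
\]
We integrate, add the two bounds, and take the infimum over $W$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:wells}}
We split the integral defining $\cE_Q(s)$ according to whether $M_Q>e^{\eps\sigma}$ or not. In the first case, $\nu_\sigma(Q)\lesssim(\log M_Q)^{k-1}$ by \eqref{eq:CLN}. This case occurs only if $M_Q>e^{\eps s}$, and then it contributes $\lesssim(\log M_Q)^k\lesssim e^{-\eps s}M_Q^2$. Therefore,
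\begin{equation}\label{eq:split}
\sum_{Q\in\Lambda}\cE_Q(s)\lesssim e^{-\eps s}\sum_{Q\in\Lambda}M_Q^2+\int_s^\infty\nu_\sigma(\Omega_\sigma)\dd\sigma .
\end{equation}
The first term has the required tail by Lemma~\ref{lem:M}.

To estimate the second term, put
\[
a_r=\log^+\frac{e^{-s/4}I_r}{r+1}\,,\qquad r\ge0 .
\]
This sequence is non-increasing and eventually zero. For $\sigma>s$, let $r(\sigma)$ be the number of indices $r$ with $a_r>\frac14(\sigma-s)$. Then $e^{-\sigma/4}I_{r(\sigma)}\le r(\sigma)+1$. If $\sigma<s+4a_0$, then $r(\sigma)\ge1$, and Lemma~\ref{lem:mass} with $r=r(\sigma)$ gives $\nu_\sigma(\Omega_\sigma)\lesssim r(\sigma)$. If $\sigma\ge s+4a_0$, the same lemma with $r=0$ gives $\nu_\sigma(\Omega_\sigma)\lesssim e^{a_0-(\sigma-s)/4}$. Since $\int_s^\infty r(\sigma)\dd\sigma=4\sum_ra_r$, we conclude that
\[
\int_s^\infty\nu_\sigma(\Omega_\sigma)\dd\sigma\lesssim1+\sum_{r\ge0}a_r .
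\]
If exactly $l$ of the numbers $a_r$ are positive, then $\exp\sum_ra_r=e^{-ls/4}I_0\cdots I_{l-1}/l!$. Hence, by Lemma~\ref{lem:moment},
\[
\Ex\exp\sum_{r\ge0}a_r\le\sum_{l\ge0}\frac{(CVe^{-s/4})^l}{l!}=\exp\bigl[CVe^{-s/4}\bigr].
\]
As $\eps<\frac14$, Markov's inequality finishes the proof. \qed

\section{Almost independence}

For a $k$-tuple $G$ of holomorphic sections, put $\|G\|_Q=\sup_{Q'}|G|_*$. Let $\Lambda$ be a family of $V$ cells. Consider real functionals $Y_{Q,i}$, where $Q\in\Lambda$ and $i=0,1,\dots$, with the following properties:
\begin{enumerate}
\item[(a)] $|Y_{Q,i}(G)|\lesssim(1+i+\log^+\|G\|_Q)^k$;
\item[(b)] $|Y_{Q,i}(G)-Y_{Q,i}(\widetilde G)|\lesssim e^{Ci}(1+\|G\|_Q+\|\widetilde G\|_Q)^C\,\|G-\widetilde G\|_Q$;
\item[(c)] $\Ex|Y_{Q,i}(F)|\lesssim e^{-ci}$.
\end{enumerate}

\begin{proposition}\label{prop:indep}
Let $t>0$, let $s\le A\log(2+V/t)$ be a non-negative integer, and let $S=\sum_{Q\in\Lambda}\sum_{i=0}^sY_{Q,i}(F)$. Then, with some $c(A)>0$,
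\[
\Pb\{|S-\Ex S|\ge t\}\le2\exp\bigl[-c(A)\min(t^2/V,\,t)\bigr].
\]
\end{proposition}

We use the Gaussian form of the geometric Brascamp--Lieb inequality; see \cite[Theorem~1]{CDP}. Let $P_1,\dots,P_l$ be orthogonal projections of finite rank in $\cH$ such that $\|\sum P_j\|\le q$, where $q\ge1$. If $\xi_j\ge0$ is a measurable function of $P_jF$, then
\begin{equation}\label{eq:BL}
\Ex\prod_j\xi_j\le\prod_j\bigl(\Ex\,\xi_j^{\,q}\bigr)^{1/q}.
\end{equation}
Here $P_jF$ is the part of the Gaussian series for $F$ that corresponds to an orthonormal basis of the range of $P_j$. We also use the norm $\|\xi\|_{\psi_1}=\inf\{b>0\colon\Ex e^{|\xi|/b}\le2\}$. Conditional expectations do not increase it.

\begin{lemma}\label{lem:proj}
For every cell $Q$ there are orthogonal projections $0=P_{Q,0}\le P_{Q,1}\le\cdots$ of finite rank such that

{\rm(i)} $\bigl\|\sum_{Q\in\Lambda}P_{Q,D}\bigr\|\lesssim D^{2m}$;

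{\rm(ii)} if $\widetilde F$ is obtained from $F$ by keeping $P_{Q,D}F$ and resampling the other coefficients, then $\|F-\widetilde F\|_Q^2$ has $\psi_1$-norm $\lesssim e^{-D/2}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:proj}]
Let $T_Q=\int_{Q''}\langle\,\cdot\,,e_x\rangle e_x\dd\mu(x)$, and let $\la_1\ge\la_2\ge\cdots$ be the eigenvalues of this operator. For $D\ge1$, let $P_{Q,D}$ be its spectral projection for $[e^{-D},\infty)$. By (R3), for any two cells,
\[
\|P_{Q_1,D}P_{Q_2,D}\|\le e^{2D}\|T_{Q_1}T_{Q_2}\|\lesssim e^{2D-c\,d(x_{Q_1},x_{Q_2})}.
\]
The left-hand side is also at most $1$, so by (R2) its sum over $Q_2$ is $\lesssim D^{2m}$. The norm in (i) equals the norm of the block matrix $(P_{Q_1,D}P_{Q_2,D})$, and Schur's test gives (i).

If a unit vector $g\in\cH$ vanishes at $x_Q$ to order $l$, then $|g|_*\lesssim(3/5)^l$ on $Q''$ by the Schwarz lemma. Such vanishing imposes at most $l^m$ linear conditions. Hence $\la_j\lesssim(3/5)^{2l}$ for $j>l^m$, and so $\sum_j\sqrt{\la_j}\lesssim1$. It follows that the eigenvalues not covered by $P_{Q,D}$ have sum $\lesssim e^{-D/2}$. Expand $F$ and $\widetilde F$ in an eigenbasis of $T_Q$, with coefficients $\zeta_j,\widetilde\zeta_j\in\C^k$. By \eqref{eq:submean}, $\|F-\widetilde F\|_Q^2\lesssim\sum\la_j|\zeta_j-\widetilde\zeta_j|^2$, where only those eigenvalues occur. The triangle inequality for the $\psi_1$-norm gives (ii).
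\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:indep}]
Let $\cF_{Q,D}$ be the $\sigma$-algebra generated by $P_{Q,D}F$. For $D\ge1$, put
\[
\Delta_{Q,i,D}=\Ex\{Y_{Q,i}(F)\mid\cF_{Q,D}\}-\Ex\{Y_{Q,i}(F)\mid\cF_{Q,D-1}\}.
\]
A weighted geometric mean of the bounds (a) and (b) gives, with a small constant $\kappa\in(0,1)$,
\[
|Y_{Q,i}(F)-Y_{Q,i}(\widetilde F)|\lesssim e^{Ci}\bigl(1+\|F\|_Q+\|\widetilde F\|_Q\bigr)\|F-\widetilde F\|_Q^\kappa .
\]
By Lemmas~\ref{lem:M} and \ref{lem:proj}(ii), the right-hand side has $\psi_1$-norm $\lesssim e^{Ci-cD}$. Averaging over the resampled coefficients, we get the same bound for $Y_{Q,i}-\Ex\{Y_{Q,i}\mid\cF_{Q,D}\}$. Thus $Y_{Q,i}-\Ex Y_{Q,i}=\sum_{D\ge1}\Delta_{Q,i,D}$ almost surely. Using also (a) and (c), we have
\[
\|\Delta_{Q,i,D}\|_{\psi_1}\le b_{i,D}:=C\min\bigl((1+i)^k,\,e^{Ci-cD}\bigr),\qquad
\Ex|\Delta_{Q,i,D}|\lesssim e^{-ci}.
\]
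The variable $\Delta=\Delta_{Q,i,D}$ is centred. So, for $|\tau|\le1/(4b_{i,D})$,
\begin{equation}\label{eq:single}
\begin{split}
\log\Ex e^{\tau\Delta}&\le\tau^2\,\Ex\bigl\{\Delta^2e^{|\tau\Delta|}\bigr\}
\le\tau^2\bigl(\Ex|\Delta|\bigr)^{1/2}\bigl(\Ex\bigl\{|\Delta|^3e^{2|\tau\Delta|}\bigr\}\bigr)^{1/2}\\
&\lesssim\tau^2e^{-ci}\,b_{i,D}^{3/2}\lesssim\tau^2e^{-c(i+D)}.
\end{split}
\end{equation}
In the last step, we use the second term of the minimum when $D$ exceeds a large multiple of $1+i$, and the first term otherwise. The same distinction shows that $(i+D)^{2m+3}b_{i,D}\lesssim(1+i)^{k+2m+3}$.

Now we estimate $\Ex e^{\la(S-\Ex S)}$. We separate the pairs $(i,D)$ by H\"older's inequality with the exponents $2(i+D)^3$, whose reciprocals have sum less than $1$. (The sum over $D$ is first truncated, and the truncation is removed by Fatou's lemma.) For each pair, we separate the cells by \eqref{eq:BL} with $q=C(i+D)^{2m}$. With $q_{i,D}=2C(i+D)^{2m+3}$, we obtain
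\[
\log\Ex e^{\la(S-\Ex S)}\le\sum_{i\le s}\sum_{D\ge1}\sum_{Q\in\Lambda}\frac1{q_{i,D}}\log\Ex e^{\la q_{i,D}\Delta_{Q,i,D}} .
\]
If $|\la|\le c(1+s)^{-k-2m-3}$, then \eqref{eq:single} applies to every term, and the right-hand side is
\[
\lesssim\la^2V\sum_{i,D}q_{i,D}\,e^{-c(i+D)}\lesssim\la^2V .
\]
Since $s\le A\log(2+V/t)$, the values $\la=\pm c_1\min(t/V,1)$ are admissible when $c_1=c_1(A)$ is small. Markov's inequality with these values proves the proposition.
\end{proof}

\section{Smooth statistics. Proof of Theorems~\ref{thm:main} and~\ref{thm:bundle}}

\subsection{Proof of Theorem~\ref{thm:general}}\label{sec:proofmain}
Let $\Lambda$ be the family of cells that meet $E$. Their number is $\lesssim V$, so it suffices to prove the theorem with $V=\#\Lambda$. Apply \eqref{eq:shallow}, \eqref{eq:CLN} and \eqref{eq:error} with $s=2/\eps$. For all the forms $\phi$ at once, we get
\[
|\nb(\phi)|\lesssim\sum_{Q\in\Lambda}(1+\log M_Q)^k+\sum_{Q\in\Lambda}\cE_Q(2/\eps).
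\]
Lemma~\ref{lem:M} and Theorem~\ref{thm:wells} now give \eqref{eq:uniform}.

To prove \eqref{eq:main}, fix $\phi$ and put
\begin{align*}
Y_{Q,0}&=\sum_{j=0}^{k-1}\int\chi_Q\,u_0\,\omega_0^j\wedge\omega^{k-1-j}\wedge dd^c\phi,\\
Y_{Q,i}&=-k\int_{i-1}^i\Bigl(\int\chi_Q\,\theta_\sigma\,\omega_\sigma^{k-1}\wedge dd^c\phi\Bigr)\dd\sigma,\qquad i\ge1.
\end{align*}
Property (a) follows from \eqref{eq:CLN}, and property (c) from \eqref{eq:Emean} and, for $i=0$, from (a). We check (b). In the chart of $Q$, the integrands are polynomials, with bounded degrees and coefficients, in $F$, its first derivatives, their conjugates, $u_0$, and $(|F|^2+e^{-\sigma}K)^{-1}$. The last quantity is $\lesssim e^i$. So the derivatives of the integrands with respect to the $1$-jet of $F$ are at most $Ce^{Ci}$ times a fixed power of one plus the size of that jet. Cauchy's estimates then give (b).

Let $s=\lceil A\log(2+V/t)\rceil$ with a large constant $A$, and let $S$ be as in Proposition~\ref{prop:indep}. By \eqref{eq:shallow} and \eqref{eq:deep}, $S=\int\phi\wedge(\omega_s^k-\omega^k)$. Hence, by \eqref{eq:error} and \eqref{eq:Emean},
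\[
|\nb(\phi)|\le|S-\Ex S|+C\sum_{Q\in\Lambda}\cE_Q(s)+CVe^{-s/2}.
\]
By choosing $A$, we make $s\ge2/\eps$ and make $Ve^{-\eps s}/t$ as small as we wish, uniformly in $t$ and $V$. Then the third term is less than $t/3$. By Theorem~\ref{thm:wells}, the second term reaches $t/3$ with probability at most $Ce^{-ct}$. Proposition~\ref{prop:indep} handles the first term. This proves Theorem~\ref{thm:general}, and with it Theorem~\ref{thm:main}. \qed

\subsection{Proof of Theorem~\ref{thm:bundle}}
Let $\cH=H^0(X,L^N)$. If a local frame of $L$ has squared norm $e^{-\psi}$, then $\gamma=dd^c\psi$ and $K=\rho_Ne^{N\psi}$, where $\rho_N$ is the Bergman density. We need two known facts:
\begin{itemize}
\item $N^{-m}\rho_N$ equals a positive constant plus $O(1/N)$ in $C^2(X)$ \cite{Ze};
\item the Bergman kernel has pointwise norm at most $CN^me^{-c\sqrt N d_\gamma(x,y)}$ \cite{MM}.
\end{itemize}
The first shows that $\omega=N\gamma+dd^cf_N$ with $\|f_N\|_{C^2}\lesssim1/N$. In particular, $\omega\simeq N\gamma$, which gives (R2). Near any point we can choose the frame so that $\psi=O(|z|^2)$. Rescaling the coordinate ball of radius $N^{-1/2}$, and multiplying the frame of $L^N$ by a constant, we get (R1). The two facts together give (R3). Thus $\cH$ is regular for large $N$, with $C_0$ independent of $N$.

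Apply Theorem~\ref{thm:general} with $E=X$, so that $V\simeq N^m$. If $dd^c\phi$ has norm at most $1$ in the metric $\gamma$, then its norm in the metric $\omega$ is $\lesssim N^{-(m-k+1)}$. A deviation $\delta N^k$ therefore corresponds to $t\simeq\delta N^{m+1}$, and \eqref{eq:main} gives the first assertion. The second follows from \eqref{eq:uniform}, because integration by parts gives $\bigl|\int\phi\wedge(N^{-k}\omega^k-\gamma^k)\bigr|\lesssim N^{-2}$. \qed

\section{The number of solutions. Proof of Theorem~\ref{thm:JLM}}

Here $X=\C^m$, $k=m$, the cells are Euclidean balls, and $R$ is large. Put $t=R^\alpha$ and $\delta=t/R^{2m-1}$. In the three ranges of $\alpha$, the quantity $R^{\Phi(\alpha)}$ equals $\delta t$, $\delta^2t$ and $t^{1+1/m}$, respectively.

\subsection{Upper bounds for $\alpha>2m-1$}
Suppose first that $\alpha\le2m$, and let $w=c\delta$ with a small $c$. Take smooth radial non-increasing functions $h_\pm$ such that
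\[
\mathbf 1_{B_{R-w}}\le h_-\le\mathbf 1_{B_R}\le h_+\le\mathbf 1_{B_{R+w}},\qquad
|\nabla h_\pm|\lesssim w^{-1},\quad|\nabla^2h_\pm|\lesssim w^{-2}.
\]
Then $|\Ex n(h_\pm)-R^{2m}|\le t/2$, so
\begin{equation}\label{eq:sandwich}
|n(R)-R^{2m}|\ge t\quad\Longrightarrow\quad\max_\pm|\nb(h_\pm)|\ge t/2 .
\end{equation}
If $\alpha>2m-1$, then $w\ge1$. Theorem~\ref{thm:main} applies to $cw^2h_\pm$ with $V\lesssim wR^{2m-1}\lesssim t$, and bounds the probability by $Ce^{-c\delta^2t}$.

If $\alpha>2m$, put $\rho=\frac12(t/2)^{1/2m}\ge R$. Take $h$ with $\mathbf 1_{B_\rho}\le h\le\mathbf 1_{B_{2\rho}}$ and $|\nabla^2h|\lesssim\rho^{-2}$. Our event forces $n(R)\ge t$, and hence $\nb(h)\ge t/2$. Theorem~\ref{thm:main} bounds its probability by $Ce^{-c\rho^2t}$, as required.

\subsection{The upper bound for $\alpha\le2m-1$}
Now $\delta\le1$. Let $h$ be either of the functions $h_\pm$ in \eqref{eq:sandwich}. It varies on a scale smaller than a cell, so we split it as $h=h_{\tt L}+h_{\tt H}$. Here $h_{\tt L}$ is a smooth radial function with bounded first and second derivatives and $\mathbf 1_{B_{R-2}}\le h_{\tt L}\le\mathbf 1_{B_{R-1}}$. By Theorem~\ref{thm:main}, $\Pb\{|\nb(h_{\tt L})|\ge t/6\}\le Ce^{-c\delta t}$.

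Let $\Lambda$ be the family of cells that meet the layer $\{R-2\le|z|\le R+1\}$, and let $V=\#\Lambda\simeq R^{2m-1}$. The functions $h_Q=\chi_Qh_{\tt H}$, $Q\in\Lambda$, add up to $h_{\tt H}$ and satisfy
\[
0\le h_Q\le\chi_Q,\qquad\|\nabla h_Q\|_{L^1}\lesssim1,\qquad\|dd^ch_Q\|_\infty\lesssim\delta^{-2}.
\]
Put $Y_{Q,0}=\int h_Q\,\omega_0^m$ and $Y_{Q,i}=\int h_Q(\omega_i^m-\omega_{i-1}^m)$ for $i\ge1$. Properties (a) and (b) hold for the same reasons as in Section~\ref{sec:proofmain}.

To check (c), note first that $\Ex\,\omega_s^m=\omega^m$. Indeed, the law of $|F|_*$ is translation invariant, so $\Ex\,\omega_s^m$ is a constant multiple of $\omega^m$. Applying \eqref{eq:shallow} to larger and larger dilates of a fixed bump, we see that the constant is $1$. Next, mollify $h_Q$ at the scale $\rho=e^{-i/6}$. This changes $h_Q$ by $O(\rho)$ in $L^1$ and produces a function with second derivatives $O(\rho^{-2})$, supported by boundedly many cells. By \eqref{eq:error} and \eqref{eq:Emean},
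\[
\Ex|Y_{Q,i}|\lesssim\rho+\rho^{-2}e^{-i/2}\lesssim e^{-i/6}.
\]

Let $s=\lceil A\log(2/\delta)\rceil$ with a large constant $A$, and let $S$ be as in Proposition~\ref{prop:indep}. Then
\[
\nb(h_{\tt H})=S-\Ex S+\sum_{Q\in\Lambda}\cR_Q,\qquad \cR_Q=n(h_Q)-\int h_Q\,\omega_s^m,
\]
and $\Pb\{|S-\Ex S|\ge t/6\}\le2e^{-c\delta t}$. It remains to estimate the sum of the $\cR_Q$.

We have two bounds. Estimate \eqref{eq:error} for $h_Q$ gives $|\cR_Q|\lesssim\delta^{-2}\cE_Q(s)$. The same estimate for $\chi_Q$, together with \eqref{eq:CLN}, gives
\[
|\cR_Q|\le n(\chi_Q)+\int\chi_Q\,\omega_s^m\lesssim\cE_Q(s)+(s+\log M_Q)^m .
\]
Call a cell $Q\in\Lambda$ \emph{singular} if $\int_Q|F|_*^{-2p}\dd\mu>e^{s/8}$, and let $J$ be the number of singular cells. If $Q$ is not singular and $M_Q\le e^{\eps s}$, then $\cE_Q(s)\lesssim e^{-s/8}$ by \eqref{eq:density}, and we use the first bound. For the other cells we use the second. Altogether,
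\begin{equation}\label{eq:four}
\sum_{Q\in\Lambda}|\cR_Q|\lesssim\delta^{-2}e^{-s/8}V+\sum_{Q\in\Lambda}\cE_Q(s)+e^{-\eps s}\sum_{Q\in\Lambda}M_Q^2+s^mJ .
\end{equation}

We claim that
\begin{equation}\label{eq:singular}
\Pb\{J\ge y\}\le e^{-cy},\qquad y\ge CVe^{-s/8}.
\end{equation}
Suppose that $J\ge y$, and let $W$ have codimension less than $l=\lceil cy\rceil$, with $c$ small. By Lemma~\ref{lem:key}(i), $\beta_W\ge\frac12$ on at least $y/2$ singular cells. Hence $I_r\gtrsim ye^{s/8}$ for all $r<l$. By Lemma~\ref{lem:moment}, this happens with probability at most $(CVe^{-s/8}/y)^l$, which proves \eqref{eq:singular}.

Fix $c_1$ so small that $\sum|\cR_Q|<t/6$ whenever each of the four terms in \eqref{eq:four} is less than $c_1t$. Then take $A$ large. The first term is less than $c_1t$. By Theorem~\ref{thm:wells}, Lemma~\ref{lem:M} and \eqref{eq:singular}, so are the other three, outside an event of probability at most $C\exp(-cts^{-m})$. Since $s^{-m}\gtrsim\delta$, we obtain $\Pb\{|\nb(h)|\ge t/2\}\le Ce^{-c\delta t}$.

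\subsection{Lower bounds for $\alpha\le2m$}
For $\alpha=2m$, our event contains the event $\{n(R)=0\}$, and Corollary~\ref{cor:hole} applies. Let $\alpha<2m$. As in \cite{NSV}, we change the variances of some coefficients.

Let $\mathcal J$ be an interval and $0<b<1$. Put $b_j=b$ for $j\in\mathcal J$, and $b_j=1$ otherwise. Let $\widetilde\Pb$ be the law under which, in every component of $F$, the coefficient $\zeta_\nu$ has variance $b_{|\nu|}$. The new kernel is $\widetilde K=\sum_jb_j|z|^{2j}/j!$. A smooth radial function $f(\log|z|^2)$ has Monge--Amp\`ere mass $f'(\log R^2)^m$ in $B_R$. So \eqref{eq:mean} gives
\[
\widetilde\Ex\,n(R)=a^m,\qquad a=\frac{\sum_jjb_j\pi_j}{\sum_jb_j\pi_j}\,,\qquad\pi_j=e^{-R^2}\frac{R^{2j}}{j!}\,.
\]
We shall arrange that
\begin{equation}\label{eq:shift}
a\le R^2-2\delta R .
\end{equation}
Then $\widetilde\Ex\,n(R)\le R^{2m}-2t$. By Markov's inequality, the event $\mathcal A=\{n(R)\le R^{2m}-t\}$ satisfies $\widetilde\Pb(\mathcal A)\ge tR^{-2m}\ge R^{-2m}$.

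If $\alpha<2m-1$, then $\delta\to0$. Take $\mathcal J=[R^2,R^2+R]$ and $b=1-A\delta$. By the central limit theorem, $\sum_{j\in\mathcal J}(j-R^2)\pi_j\gtrsim R$, so \eqref{eq:shift} holds for a large constant $A$. We have changed $l\lesssim R^{2m-1}$ coefficients, and
\[
\Ex\bigl\{({\rm d}\widetilde\Pb/{\rm d}\Pb)^2\bigr\}=\bigl(1-(1-b)^2\bigr)^{-l}\le e^{C\delta t}.
\]
The Cauchy--Schwarz inequality gives $\Pb(\mathcal A)\ge R^{-4m}e^{-C\delta t}$.

If $2m-1\le\alpha<2m$, then $1\le\delta=o(R)$. Take $\mathcal J=(R^2-4\delta R,\,R^2+A\delta R]$ and $b=e^{-A\delta^2}$. By Stirling's formula, the Poisson law $(\pi_j)$ has mass at least $e^{-C\delta^2}$ to the left of $\mathcal J$, where $C$ does not depend on $A$. By Chernoff's bound, it has mass at most $e^{-A^2\delta^2/4}$ to the right of $\mathcal J$. The function $j-R^2+2\delta R$ has norm at most $3\delta R$ in $L^2(\pi)$. Therefore,
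\[
\sum_j(j-R^2+2\delta R)\,b_j\pi_j\le\delta R\bigl(-2e^{-C\delta^2}+3e^{-A\delta^2}+3e^{-A^2\delta^2/8}\bigr)<0
\]
for a large constant $A$, and \eqref{eq:shift} follows. This time we have changed $l\lesssim\delta R^{2m-1}=t$ coefficients, and ${\rm d}\widetilde\Pb/{\rm d}\Pb\le b^{-l}$. Hence $\Pb(\mathcal A)\ge R^{-2m}e^{-C\delta^2t}$.

In both cases, the power of $R$ is absorbed by the exponential, since $\Phi(\alpha)>0$.

\subsection{The lower bound for $\alpha>2m$}
Following Krishnapur \cite{Kr}, we make one monomial dominate in each equation. Let $D=\lceil(2t)^{1/m}\rceil$. For each $i$, require the following of the coefficients of $F_i$:
\begin{itemize}
\item $|\zeta_\nu|\ge1$ when $z^\nu=z_i^D$;
\item $|\zeta_\nu|\le D^{-2D}$ for all other $\nu$ with $|\nu|\le4D$;
\item $|\zeta_\nu|\le|\nu|$ for $|\nu|>4D$.
\end{itemize}
This event has probability at least $\exp(-CD^{m+1}\log D)$. On the unit sphere, the vector formed by the $m$ chosen terms has length at least $m^{-D/2}(D!)^{-1/2}\ge D^{-D}$. Also, $\sum_{|\nu|=j}|z^\nu|/\sqrt{\nu!}\le(j+1)^{m/2}/\sqrt{j!}$ there, so all the other terms add up to $O(D^{-3D/2})$. By Rouch\'e's theorem for holomorphic maps, $F$ has $D^m$ zeroes in $B_1$. Since $D^m\ge2t\ge R^{2m}+t$ and $D^{m+1}\simeq R^{\Phi(\alpha)}$, the proof of Theorem~\ref{thm:JLM} is complete. \qed

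\begin{thebibliography}{99}

\bibitem{BT} E. Bedford, B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. {\bf149} (1982).

\bibitem{Be} R. Berman, \emph{Large deviations for Gibbs measures with singular Hamiltonians and emergence of K\"ahler--Einstein metrics}, Comm. Math. Phys. {\bf354} (2017).

\bibitem{BSZ} P. Bleher, B. Shiffman, S. Zelditch, \emph{Universality and scaling of correlations between zeros on complex manifolds}, Invent. Math. {\bf142} (2000).

\bibitem{CDP} W.-K. Chen, N. Dafnis, G. Paouris, \emph{Improved H\"older and reverse H\"older inequalities for Gaussian random vectors}, Adv. Math. {\bf280} (2015).

\bibitem{De} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, open content book, Institut Fourier, 2012.

\bibitem{DS} T.-C. Dinh, N. Sibony, \emph{Distribution des valeurs de transformations m\'eromorphes et applications}, Comment. Math. Helv. {\bf81} (2006).

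\bibitem{EK} A. Edelman, E. Kostlan, \emph{How many zeros of a random polynomial are real?}, Bull. Amer. Math. Soc. {\bf32} (1995).

\bibitem{Guo} B. Guo, \emph{Central limit theorems for common zeros via Bergman kernels}, arXiv:2603.04588.

\bibitem{JLM} B. Jancovici, J. L. Lebowitz, G. Manificat, \emph{Large charge fluctuations in classical Coulomb systems}, J. Stat. Phys. {\bf72} (1993).

\bibitem{Ko} S. Ko{\l}odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. {\bf180} (1998).

\bibitem{Kr} M. Krishnapur, \emph{Overcrowding estimates for zeroes of planar and hyperbolic Gaussian analytic functions}, J. Stat. Phys. {\bf124} (2006).

\bibitem{MM} X. Ma, G. Marinescu, \emph{Exponential estimate for the asymptotics of Bergman kernels}, Math. Ann. {\bf362} (2015).

\bibitem{NS} F. Nazarov, M. Sodin, \emph{Fluctuations in random complex zeroes: asymptotic normality revisited}, Int. Math. Res. Not. (2011).

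\bibitem{NS2} F. Nazarov, M. Sodin, \emph{Random complex zeroes and random nodal lines}, Proceedings of the ICM, Hyderabad, 2010; arXiv:1003.4237.

\bibitem{NSV} F. Nazarov, M. Sodin, A. Volberg, \emph{The Jancovici--Lebowitz--Manificat law for large fluctuations of random complex zeroes}, Comm. Math. Phys. {\bf284} (2008).

\bibitem{SZ1} B. Shiffman, S. Zelditch, \emph{Number variance of random zeros on complex manifolds}, Geom. Funct. Anal. {\bf18} (2008).

\bibitem{SZ2} B. Shiffman, S. Zelditch, \emph{Number variance of random zeros on complex manifolds, II: smooth statistics}, Pure Appl. Math. Q. {\bf6} (2010).

\bibitem{SZZ} B. Shiffman, S. Zelditch, S. Zrebiec, \emph{Overcrowding and hole probabilities for random zeros on complex manifolds}, Indiana Univ. Math. J. {\bf57} (2008).

\bibitem{ST} M. Sodin, B. Tsirelson, \emph{Random complex zeroes. I. Asymptotic normality}, Israel J. Math. {\bf144} (2004); \emph{III. Decay of the hole probability}, ibid. {\bf147} (2005).

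\bibitem{Ts} B. Tsirelson, \emph{Moderate deviations for random fields and random complex zeroes}, arXiv:0801.1050.

\bibitem{Ze} S. Zelditch, \emph{Szeg\H{o} kernels and a theorem of Tian}, Int. Math. Res. Not. (1998).

\bibitem{Zr} S. Zrebiec, \emph{The zeros of flat Gaussian random holomorphic functions on $\C^n$, and hole probability}, Michigan Math. J. {\bf55} (2007).

\end{thebibliography}

\end{document}
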